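# Exact induction and maximal wavefront sets for real Arthur packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adams, Ionov, Mason-Brown and Vogan proved that real Arthur packets are unitary by showing that their members occur in representations induced from unipotent packets. Yang showed that, for the Jordan decomposition, nothing else occurs. We prove an exact induction formula, including multiplicities and the action of the component group. It holds for arbitrary real parabolic subgroups and for cohomological induction in a closed dominant range. The inducing parameter need not be unipotent, and a range of unbounded parameters is allowed. We also determine the maximal wavefront orbit of every Adams–Barbasch–Vogan micro-packet and show that it is attained on the quasi-split form. This completes Jiang's conjecture for real reductive groups.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb R$. We use the framework of [ABV], recalled in [AIMV, §§2–3], and fix an extended group $G^\Gamma$ and an E-group ${}^\vee G^\Gamma$. Representations are projective representations of strong real forms, of the type prescribed by the E-group. The extended group singles out a quasi-split strong real form $\delta_0$.

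Let $\psi$ be an Arthur parameter, and let $A_\psi$ be the component group of its centralizer in the algebraic universal cover ${}^\vee G^{alg}$. To each irreducible $\pi$, [ABV] attaches a finite-dimensional representation $\chi_\psi(\pi)$ of $A_\psi$. The packet and its virtual characters are
$$\Pi_\psi=\{\pi:\chi_\psi(\pi)\ne0\},\qquad \eta_\psi(s)=\sum_\pi\varepsilon_\psi(\pi)\operatorname{tr}(s,\chi_\psi(\pi))\,\pi .$$
Here $\varepsilon_\psi(\pi)=\operatorname{kt}(\pi)(-1)^{d(\pi)-d(\psi)}$, where $\operatorname{kt}$ is the Kottwitz sign and $d$ denotes the dimension of the orbit of a geometric parameter.

### 1.1. Previous results

A *decomposition* of $\psi$ [AIMV, §4.4] consists of Levi subgroups $M_2\subset M_1\subset G$ and parabolic subgroups such that:

- $\psi$ factors through a unipotent parameter $\psi_2$ of $M_2$;
- $M_2\subset M_1$ defines cohomological induction $\mathbf I_2$ in the weakly fair range;
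- $M_1\subset G$ defines real parabolic induction $\mathbf I_1$.

It is *Jordan* if ${}^\vee M_1$ and ${}^\vee M_2$ are the centralizers of $\psi(\mathbb R_{>0})$ and $\psi(\mathbb C^\times)$. Write $\iota$ for the natural map of component groups.

The main theorem of [AIMV, §4.5] asserts
$$\Pi_\psi\subseteq\bigcup_{\sigma\in\Pi_{\psi_2}}\{\text{constituents of }\mathbf I_1\mathbf I_2\sigma\},\tag{1}$$
$$\eta_\psi(\iota s)=\kappa\,\mathbf I_1\mathbf I_2\,\eta_{\psi_2}(s),\tag{2}$$
with an explicit sign $\kappa$. Unitarity of $\Pi_\psi$ follows from (1) and the unipotent case. Identity (2) is proved for all $s$ for Jordan decompositions, and otherwise only for $s=1$.

Yang [Y] proved the conjecture of [AIMV] that (1) is an equality for Jordan decompositions. In that case the real induction step creates no reducibility, and the cohomological step is in the strictly fair range.

Earlier results concern classical groups (Mœglin–Renard [MR], with the comparison theorems [AAM, AM]) and Adams–Johnson packets (Arancibia [Ar]).

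Let $\mathbb O(\pi)$ be the dense nilpotent orbit in the associated variety of $\operatorname{Ann}\pi$. It is the complex wavefront orbit of $\pi$. Let $d_{BV}(\psi)$ be the Barbasch–Vogan dual of $\psi|_{SL_2}$. Jiang's conjecture [LS, Conjecture 1.7] predicts that $\mathbb O(\pi)\subset\overline{d_{BV}(\psi)}$ for $\pi\in\Pi_\psi$, and that this bound is attained on the quasi-split form. The upper bound is proved in [AIMV, §4.6].

### 1.2. New results

A *generalized Arthur parameter* is defined like an Arthur parameter, but $\psi(W_{\mathbb R})$ need not be bounded. Define $\zeta,\nu\in{}^\vee\mathfrak g$ by
$$\psi(re^{it})=r^{2\nu}\exp(it\zeta)\qquad(r>0,\ t\in\mathbb R).$$
Call $\psi$ *nondegenerate* if its Arthur covector has an open orbit in the conormal bundle (§2.2). By Lemma 1, this holds whenever
$$|\operatorname{Re}z|<1\quad\text{for every eigenvalue $z$ of }\operatorname{ad}\nu.\tag{3}$$
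Condition (3) covers all Arthur parameters. For classical groups it also covers the parameters $\Psi^+_{\rm unit}$ of [A, §1.5], which are needed in the absence of the Ramanujan conjecture. For nondegenerate $\psi$ the definitions above still apply, and $\Pi_\psi$ is the ABV micro-packet of $\varphi_\psi$.

An *induction datum* [AIMV, §§4.1–4.3] consists of compatibly normalized Levi subgroups $M^\Gamma\subset G^\Gamma$ and ${}^\vee M^\Gamma\subset{}^\vee G^\Gamma$, and a parabolic subgroup with dual ${}^\vee M\,{}^\vee U$. We use both kinds considered there.

- **Real data.** Here ${}^\vee M^\Gamma$ normalizes ${}^\vee U$. Let $\mathbf I$ be normalized parabolic induction, and put $\kappa=1$.
- **Cohomological data** (called $\theta$-stable in [AIMV]). Here ${}^\vee M^\Gamma\setminus{}^\vee M$ takes ${}^\vee U$ to its opposite. Let $\mathbf I$ be the Euler characteristic of cohomological induction, and let $\kappa$ be the sign of [AIMV, §4.3].

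In both cases $\mathbf I$ is zero on strong real forms of $M$ that are not strong real forms of $G$. Write $[\mathbf I\sigma:\pi]\in\mathbb Z$ for the coefficient of $\pi$ in $\mathbf I\sigma$.

**Theorem A.** *Fix a real or cohomological induction datum. Let $\psi_M$ be a generalized Arthur parameter of $M$ whose composite $\psi$ with ${}^\vee M^\Gamma\subset{}^\vee G^\Gamma$ is nondegenerate. In the cohomological case, assume that $\operatorname{ad}\zeta$ has nonnegative eigenvalues on ${}^\vee\mathfrak u$. Put $n(\sigma,\pi)=|[\mathbf I\sigma:\pi]|$.*

1. *For every irreducible $\pi$ there is an isomorphism of $A_{\psi_M}$-modules*
$$\iota^*\chi_\psi(\pi)\cong\bigoplus_{\sigma\in\Pi_{\psi_M}}\chi_{\psi_M}(\sigma)^{\oplus n(\sigma,\pi)}.$$
2. *For $\sigma\in\Pi_{\psi_M}$ one has $[\mathbf I\sigma:\pi]=\kappa\,\varepsilon_{\psi_M}(\sigma)\,\varepsilon_\psi(\pi)\,n(\sigma,\pi)$.*
3. *The packet $\Pi_\psi$ is exactly the set of constituents of the $\mathbf I\sigma$ with $\sigma\in\Pi_{\psi_M}$. For all $s\in A_{\psi_M}$ one has $\eta_\psi(\iota s)=\kappa\,\mathbf I\eta_{\psi_M}(s)$.*

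The map $\iota$ is in general neither injective nor surjective. For real data, $n(\sigma,\pi)$ is the usual Jordan–Hölder multiplicity.

**Corollary B.** *Take any decomposition of an Arthur parameter $\psi$. For $\sigma\in\Pi_{\psi_2}$, let $\mathcal R(\sigma)$ be the unitary representation, possibly zero, obtained by cohomological induction in the middle degree followed by real parabolic induction. On each strong real form of $G$ there is an $A_{\psi_2}$-equivariant isomorphism of unitary representations*
$$\bigoplus_{\pi\in\Pi_\psi}\pi\boxtimes\iota^*\chi_\psi(\pi)\ \cong\ \bigoplus_{\sigma\in\Pi_{\psi_2}}\mathcal R(\sigma)\boxtimes\chi_{\psi_2}(\sigma).$$
*In particular, for every decomposition, (1) is an equality and (2) holds for all $s$.*

These results have the following consequences.

- For every real reductive group, representations of Arthur type are closed under taking constituents of parabolic induction.
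- For bounded $\psi_M$, all constituents of $\mathbf I\sigma$ in Theorem A are unitary, by [AIMV]. In the cohomological case, $\sigma$ need be neither weakly unipotent nor in the weakly good range.
- Every Arthur packet, together with $\iota^*\chi_\psi$, is computed exactly from a distinguished packet, since distinguished decompositions always exist [AIMV, §4.4].

We do not assert unitarity for unbounded parameters.

The group $SL_2(\mathbb R)$ shows that neither hypothesis of Theorem A can be dropped. When $\operatorname{ad}\nu$ has eigenvalue $1$, the principal series containing the trivial representation also contains discrete series outside its micro-packet. When $\zeta$ is negative, $\mathbf I\sigma$ contains a finite-dimensional representation outside the discrete series packet.

Our last result applies to all Langlands parameters.

**Theorem C.** *Let $\varphi$ be any Langlands parameter, let $\Pi^{mic}_\varphi$ be its micro-packet, and let $\mathbb O_\varphi$ be the nilpotent orbit defined by (9) below.*

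1. *Every $\pi\in\Pi_\varphi^{mic}$ satisfies $\mathbb O(\pi)\subset\overline{\mathbb O_\varphi}$.*
2. *Some representation $\pi\in\Pi^{mic}_\varphi$ of the quasi-split form $\delta_0$ has $\mathbb O(\pi)=\mathbb O_\varphi$.*
3. *If $\varphi=\varphi_\psi$ with $\psi$ nondegenerate, then $\mathbb O_\varphi=d_{BV}(\psi)$.*

*Thus Jiang's conjecture, including attainment of the bound, holds for all real reductive groups.*

### 1.3. Method

Both kinds of induction are dual to one constant-term functor on the dual flag variety (§3). We compute its Morse groups using contracting flows (§4). This computation does not need the three-parabolics theorem used in [AIMV] and [Y].

For real data, it is an instance of the principle that hyperbolic localization [Br] commutes with vanishing cycles [Ri]; we give a direct proof. The use of perverse exactness of Morse groups to exclude cancellation also appears in [Y]. The proof of Theorem C is independent of Theorem A.

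## 2. Geometric preliminaries

### 2.1. The parameter space

Let $\varphi$ be a Langlands parameter with infinitesimal character $\lambda$. Put
$$y=\exp(\pi i\lambda)\varphi(j),\qquad R=Z_{{}^\vee G}(\exp2\pi i\lambda)^0,\qquad\theta=\operatorname{Ad}(y)|_R,\qquad K=R^\theta.$$
Let $P\subset R$ be the parabolic subgroup on whose Lie algebra $\operatorname{ad}\lambda$ is nonnegative. Put $X=R/P$, with base point $x$, and put $S=Kx$.

The connected component of the ABV parameter space containing $\varphi$ is ${}^\vee G\times_KX$ [ABV, Ch. 6]. We work on $X$ and measure orbit dimensions there. This does not change $d(\pi)-d(\psi)$. All complexes on $X$ are constructible and equivariant for the preimage of $K$ in ${}^\vee G^{alg}$.

The simple perverse sheaves $\mathcal P(\pi)$ on $X$ are indexed by the irreducible representations attached to this component. By [ABV, Theorem 1.24], the Grothendieck groups are paired by
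$$\langle\pi,\mathcal P(\pi')\rangle=\operatorname{kt}(\pi)(-1)^{d(\pi)}\delta_{\pi,\pi'}.\tag{4}$$
Under this pairing, standard representations are dual, up to Kottwitz signs, to local systems extended by zero. The micro-packet $\Pi^{mic}_\varphi$ consists of those $\pi$ for which $T_S^*X$ lies in the singular support $SS(\mathcal P(\pi))$.

Fix a nondegenerate symmetric form $B$ on $\mathfrak r$, invariant under $R$ and $\theta$. We use it to identify covectors on $X$ with elements of $\mathfrak r$.

### 2.2. The Arthur covector

Now let $\varphi=\varphi_\psi$, and let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of $\psi$. The elements $\zeta,\nu$ commute with each other and with the triple, and
$$\lambda=\tfrac12h+\nu+\tfrac12\zeta,\qquad\theta\lambda=\tfrac12h+\nu-\tfrac12\zeta.$$
Let $\mathfrak r_{a,b}$, for $a,b\in\mathbb Z$, be the joint eigenspaces of $\operatorname{ad}\lambda$ and $\operatorname{ad}\theta\lambda$. Then $\theta\mathfrak r_{a,b}=\mathfrak r_{b,a}$, $e\in\mathfrak r_{1,1}$ and $\theta e=-e$. Moreover
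$$T^*_{S,x}X=\Big(\bigoplus_{a,b>0}\mathfrak r_{a,b}\Big)^{-\theta},\qquad\mathfrak k\cap\mathfrak p=\Big(\bigoplus_{a,b\ge0}\mathfrak r_{a,b}\Big)^{\theta}.$$
By definition, $\psi$ is nondegenerate if $[\mathfrak k\cap\mathfrak p,e]=T^*_{S,x}X$.

**Lemma 1.** *Condition (3) implies that $\psi$ is nondegenerate. If $\psi$ is nondegenerate, then so is any $\psi_M$ through which it factors as in Theorem A, and $(x,e)$ lies in the closure of no conormal bundle other than $T_S^*X$.*

*Proof.* On $\mathfrak r_{a,b}$ we have $\operatorname{ad}h=a+b-2\operatorname{ad}\nu$. If (3) holds and $a,b\ge1$, all eigenvalues of this operator are positive. By $\mathfrak{sl}_2$-theory, $\operatorname{ad}e:\mathfrak r_{a-1,b-1}\to\mathfrak r_{a,b}$ is onto. Since $\operatorname{ad}e$ anticommutes with $\theta$, the first claim follows.

Put $\mathfrak l=\mathfrak r\cap{}^\vee\mathfrak m$. The splitting $\mathfrak r=\mathfrak l\oplus\mathfrak l^\perp$ is compatible with $\theta$, with $\operatorname{ad}e$ and with the bigrading. So surjectivity passes to $\mathfrak l$.

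Finally, the covectors lying in no other conormal closure form a dense $K$-stable subset of $T_S^*X$. This subset meets the open orbit of $(x,e)$, and hence contains it. ∎

Until §6, assume that $\psi$ is nondegenerate. Put
$$\mathfrak n^-=\bigoplus_{a<0}\mathfrak r_{a,b},\qquad\mathfrak w=\bigoplus_{a,b<0}\mathfrak r_{a,b},\qquad V=\mathfrak w^{-\theta}.$$
We identify $\mathfrak n^-$ with an open subset of $X$ by $v\mapsto\exp(v)x$. Projecting $\mathfrak k$ to $\mathfrak r/\mathfrak p$ gives
$$T_xS=\mathfrak w^\theta\oplus\bigoplus_{a<0\le b}\mathfrak r_{a,b}.$$
Hence *every linear complement of $\mathfrak w^\theta$ in $\mathfrak w$ is a normal slice to $S$ at $x$.* In particular, $V$ is a normal slice.

The linear function $F(v)=B(e,v)$ on $\mathfrak n^-$ has differential $e$ at $x$. The one-parameter subgroup
$$g_t=\exp\big(t(\lambda+\theta\lambda)\big)\in K\qquad(t\in\mathbb R)$$
acts on $\mathfrak r_{a,b}$ by $\exp(t(a+b))$. It contracts $\mathfrak w$ as $t\to+\infty$, and it multiplies $F$ by positive constants.

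### 2.3. Morse groups

We use the following facts from [GM, Part II, Ch. 6] and [ABV, Ch. 24]. For a complex normal slice $N$ to $S$ at $x$, put
$$\chi(\mathcal F)=\big(R\Gamma_{N\cap\{\operatorname{Re}F\ge0\}}\mathcal F\big)_x[\dim S].$$
Its cohomology is canonically independent of $N$. It carries an action of the component group of the stabilizer of $(x,e)$. Elements preserving $N$ and $F$ act by transport of structure.

For perverse $\mathcal F$, the cohomology is concentrated in degree zero. Consequently, for every complex,
$$H^k\chi(\mathcal F)=\chi({}^pH^k\mathcal F).\tag{5}$$
By definition, $\chi_\psi(\pi)=\chi(\mathcal P(\pi))$.

**Lemma 2.** *Let $\Phi_t$ be a continuous flow on a manifold $Y$. Let $\varrho:Y\to[0,\infty)$ be a proper continuous function with $\varrho(\Phi_tz)\le\exp(-2t)\varrho(z)$ for $t\ge0$. Let $\mathcal G$ be a bounded complex whose cohomology sheaves are locally constant along trajectories. Then restriction gives*
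$$R\Gamma(Y,\mathcal G)\cong R\Gamma(\varrho^{-1}(0),\mathcal G).$$

*Proof.* Put $Y_\epsilon=\{\varrho<\epsilon\}$. For each $z$, the set of $t$ with $\Phi_tz\in Y_\epsilon$ is a nonempty interval. By the basic property of conic sheaves [KS, Corollary 3.7.3], restriction from $Y$ to $Y_\epsilon$ is an isomorphism on cohomology. The $Y_\epsilon$ form a basis of neighbourhoods of the compact set $\varrho^{-1}(0)$. Take the direct limit. ∎

For a linear subspace $N\subset\mathfrak n^-$, define the global cohomology with supports
$$C(N,\mathcal F)=R\Gamma_{N\cap\{\operatorname{Re}F\ge0\}}(\mathfrak n^-,\mathcal F).$$
If $N$ is a $g_t$-stable complement of $\mathfrak w^\theta$ in $\mathfrak w$, then Lemma 2, applied to $g_t$ on $N$, gives
$$C(N,\mathcal F)\cong\chi(\mathcal F)[-\dim S].\tag{6}$$

**Lemma 3.** *Let $i_V:V\to X$ be the inclusion. The complex $\mathcal G=R\Gamma_{\{\operatorname{Re}F\ge0\}}(i_V^!\mathcal F)$ on $V$ has zero stalk at every $v\ne0$ with $F(v)=0$.*

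*Proof.* Using $g_t$, we may assume that $v$ is arbitrarily close to $0$. It suffices to show that $(v,dF)\notin SS(i_V^!\mathcal F)$.

Near $0$, the slice $V$ is transverse to all $K$-orbits. So this singular support consists of restrictions to $V$ of covectors conormal to orbits. Suppose that $v_n\to0$, $v_n\ne0$, and that a conormal covector $\xi_n$ at $v_n$ restricts to $dF$. Then $\xi_n$ vanishes on $\mathfrak k\cdot v_n$ and equals $dF$ on $V$. Transversality forces $\xi_n\to e$. But $v_n\notin S$ for large $n$, contradicting Lemma 1. ∎

## 3. Induction is dual to a constant term

We are now in the situation of Theorem A. Put
$$L=R\cap{}^\vee M,\qquad U=R\cap{}^\vee U,\qquad Q=LU.$$
Then $Q$ is a parabolic subgroup of $R$, and $\mathfrak l$ contains $\lambda$, $\theta\lambda$ and $e$. The involution $\theta$ preserves $L$. It preserves $U$ in the real case, and takes $U$ to its opposite in the cohomological case.

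The flag variety attached to $\psi_M$ is $X_L=Lx\subset X$. We use a subscript $L$ for the objects of §2 attached to it.

Since $Q\cap P=(L\cap P)(U\cap P)$, there are maps
$$X_L\xleftarrow{\ p\ }Qx\xrightarrow{\ i\ }X,\qquad p(ulx)=lx.$$
Define the derived functor $\mathcal J=p_*i^!$, from equivariant complexes on $X$ to equivariant complexes on $X_L$.

**Proposition 4.** *If $\sigma$ is attached to $X_L$, then $\mathbf I\sigma$ is a combination of representations attached to $X$, and*
$$\langle\mathbf I\sigma,\mathcal F\rangle=\kappa\langle\sigma,\mathcal J\mathcal F\rangle.$$

*Proof.* We use three results of [AIMV]. They hold for arbitrary representations, not only for members of Arthur packets.

- **(I1)** For a real datum, $\mathbf I$ is the transpose of restriction of sheaves from the parameter space of $G$ to that of $M$ [AIMV, §4.2].
- **(I2)** For a cohomological datum in the good range, that transpose is $\kappa\mathbf I$ [AIMV, §4.3].
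- **(I3)** Let $\mu$ be an algebraic character of $M$ with $\lambda+\mu$ in the good range, and let $P'\subset R$ be the parabolic subgroup defined by $\lambda+\mu$. Let $q,q'$ be the projections from $R/(P\cap P')$ to $R/P$ and $R/P'$. Then $\langle\mathbf I\sigma,\mathcal F\rangle=\langle\mathbf I(\sigma\otimes\mu),q'_!q^*\mathcal F\rangle$. This combines the coherence of induced families with the duality between coherent continuation and convolution [AIMV, §§2.10, 3.6].

These operations respect connected components of parameter spaces, which gives the first assertion.

We may replace $\mathcal J$ by $p_!i^*$ on Grothendieck groups. Indeed, the equivariant local systems have finite monodromy. So Verdier duality $\mathbb D$ and complex conjugation of coefficients have the same effect on simple perverse sheaves. Conjugation commutes with $p_!i^*$, and $\mathcal J=\mathbb D\,p_!i^*\,\mathbb D$.

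*Cohomological case.* Let $\mu$ be a large even multiple of the determinant character of the nilradical of the inducing parabolic. Twisting by $\mu$ does not change $y$, $X_L$ or $\mathcal P(\sigma)$. We have $P'=(L\cap P)U$, so $LP'=Q$ and $P\cap P'=Q\cap P$. Thus $q$ identifies $q'^{-1}(LP'/P')$ with $Qx$, and $q'$ becomes $p$. By base change,
$$(q'_!q^*\mathcal F)|_{X_L}=p_!i^*\mathcal F.$$
Now apply (I3) and (I2).

*Real case.* Let $\tau:\mathbb C^\times\to Z({}^\vee M)$ be the sum of the coroots of ${}^\vee\mathfrak u$. It is fixed by $\theta$ and has positive weights on $\mathfrak u$.

By (I1), it suffices to compare stalks at each $x'\in X_L$. We must show that $R\Gamma_c(Ux',\mathcal F)$ and $\mathcal F_{x'}$ give the same virtual representation of the component group of the stabilizer.

The stabilizer acts through an algebraic group. After replacing $\tau$ by a multiple, it lifts to a central cocharacter of that group. Each component contains an element $s$ of finite order. If $z\in\mathbb C^\times$ has sufficiently large prime order, then $\tau(z)$ is a power of $s\tau(z)$, and its only fixed point on $Ux'$ is $x'$. The Lefschetz formula for automorphisms of finite order (see [ABV, Ch. 25]) shows that the two traces of $s\tau(z)$ agree. Since $s\tau(z)$ and $s$ lie in the same component, this proves the claim. ∎

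## 4. Morse groups of the constant term

**Proposition 5.** *There is an integer $c\equiv\dim S-\dim S_L\pmod2$ such that, for all $\mathcal F$ and $k$,*
$$H^{k+c}\chi_L(\mathcal J\mathcal F)\cong\iota^*H^k\chi(\mathcal F)$$
*as representations of $A_{\psi_M}$.*

*Proof.* Let $Z$ be the centralizer of $\psi_M$ in ${}^\vee M$. It lies in the connected group $Z_{{}^\vee M}(\lambda)$ and commutes with $y$, so $Z\subset L^\theta$. It preserves the bigrading, $\mathfrak u$, $V$, $V_L$ and $F$. All comparison maps below are equivariant for the preimage of $Z$ in ${}^\vee M^{alg}$.

**Step 1: base change.** We have $Ux=\exp(\mathfrak u\cap\mathfrak n^-)x$, and $\mathfrak u\cap\mathfrak n^-$ is an ideal of $\mathfrak q\cap\mathfrak n^-$. Therefore, over the chart $\mathfrak l\cap\mathfrak n^-$ of $X_L$, the map $p$ is the linear projection $\mathfrak q\cap\mathfrak n^-\to\mathfrak l\cap\mathfrak n^-$. Put
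$$N=p^{-1}(V_L)=V_L\oplus(\mathfrak u\cap\mathfrak n^-).$$
Since $B(e,\mathfrak u)=0$, we have $F|_N=F_L\circ p$. Base change and (6) for $L$ give
$$\chi_L(\mathcal J\mathcal F)[-\dim S_L]\cong C_L(V_L,\mathcal J\mathcal F)\cong C(N,\mathcal F).\tag{7}$$

**Step 2: the cohomological case.** The operator $\operatorname{ad}\zeta$ acts on $\mathfrak r_{a,b}$ by $a-b$. By hypothesis, $a\ge b$ on $\mathfrak u$. Hence $\mathfrak u\cap\mathfrak n^-=\mathfrak u\cap\mathfrak w$, and so $N\subset\mathfrak w$.

Since $\theta\mathfrak u$ is opposite to $\mathfrak u$,
$$\mathfrak w=\mathfrak w_L\oplus(\mathfrak u\cap\mathfrak w)\oplus\theta(\mathfrak u\cap\mathfrak w).$$
It follows that $N$ is a $g_t$-stable complement of $\mathfrak w^\theta$ in $\mathfrak w$. Thus (6) applies to $N$. With (7), this proves the proposition with $c=\dim S-\dim S_L$.

**Step 3: the real case, directions along orbits.** The cocharacter $\tau$ of §3 takes values in $Z$. Decompose $V=V_-\oplus V_L\oplus V_+$ according to the signs of its weights, and put $V'=V_L\oplus V_+$. Let
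$$\mathfrak c=\mathfrak u^\theta\cap\bigoplus_{\min(a,b)<0}\mathfrak r_{a,b}.$$
Projection along $\mathfrak p$ maps $\mathfrak c$ isomorphically onto a complement of $V_+$ in $\mathfrak u\cap\mathfrak n^-$. Since $N\subset X$ is $U$-stable, we can define
$$m:\mathfrak c\times V'\to N,\qquad m(\xi,v)=\exp(\xi)\exp(v)x.$$
This map commutes with $Z$, with $g_t$, and with the projections to $V_L$. Its differential is invertible at the origin. Using $g_t$, it is invertible along all of $\{0\}\times V_L$.

Over each point of $V_L$, the map $m$ is a $\tau$-equivariant map between vector spaces with positive weights, and it is a local isomorphism at their origins. Contraction by $\tau$ shows that it is an isomorphism on that fibre. Hence $m$ is an isomorphism.

Since $\exp\mathfrak c\subset K$, equivariance identifies $m^!i_N^!\mathcal F$ with $\mathrm{pr}_{V'}^!\,i_{V'}^!\mathcal F$. Also $F\circ m=F\circ\mathrm{pr}_{V'}$. Therefore
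$$C(N,\mathcal F)\cong C(V',\mathcal F)[2\dim\mathfrak c].\tag{8}$$
No orientation character occurs, because $Z$ acts complex linearly on $\mathfrak c$.

**Step 4: the real case, normal directions.** We claim that the natural equivariant map $C(V',\mathcal F)\to C(V,\mathcal F)$ is an isomorphism. Its cone is $R\Gamma(V\setminus V',\mathcal G)$, with $\mathcal G$ as in Lemma 3. We show that this cone vanishes.

The cohomology sheaves of $\mathcal G$ are locally constant along the orbits of the commuting groups $\{g_t\}$ and $\tau(\mathbb R_{>0})$. Choose a Hermitian norm on $V$ for which their joint weight spaces are orthogonal. Let $\Sigma$ be the unit sphere of $V_-$. The action of $\tau$ gives a homeomorphism
$$\mathbb R_{>0}\times(\Sigma\times V')\to V\setminus V'.$$
So the cone is $R\Gamma(\Sigma\times V',\mathcal G)$.

Define a flow on $\Sigma\times V'$ by $\Phi_t(v)=\tau(r)g_tv$, where $r>0$ is the unique number for which the $V_-$-component has norm one. For $t\ge0$, the element $g_t$ shrinks $V_-$. Since $\tau$ has negative weights there, $r\le1$. Thus $\tau(r)$ has operator norm at most one on $V'$.

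Consequently the norm $\varrho$ of the $V'$-component satisfies $\varrho(\Phi_tv)\le\exp(-2t)\varrho(v)$. By Lemma 2, the cone is $R\Gamma(\Sigma,\mathcal G)$. This is zero by Lemma 3, because $F$ vanishes on $V_-$.

Combining the claim with (6), (7) and (8) proves the proposition, with $c=\dim S-\dim S_L-2\dim\mathfrak c$. ∎

## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* If $\pi$ is not attached to $X$, both sides of assertions 1 and 2 vanish, by Proposition 4. Otherwise, apply Proposition 5 to $\mathcal P(\pi)$. By (5),
$$\chi_L\big({}^pH^k\mathcal J\mathcal P(\pi)\big)\cong\begin{cases}\iota^*\chi_\psi(\pi)&k=c,\\0&k\ne c.\end{cases}$$
The functor $\chi_L$ is exact on perverse sheaves. Hence, for $\sigma\in\Pi_{\psi_M}$, the sheaf $\mathcal P(\sigma)$ can be a composition factor of ${}^pH^k\mathcal J\mathcal P(\pi)$ only when $k=c$. Let $m(\sigma,\pi)\ge0$ be its multiplicity in that degree.

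Finite-dimensional continuous representations of the profinite group $A_{\psi_M}$ are semisimple. Therefore
$$\iota^*\chi_\psi(\pi)\cong\bigoplus_{\sigma\in\Pi_{\psi_M}}\chi_{\psi_M}(\sigma)^{\oplus m(\sigma,\pi)}.$$
On the other hand, Proposition 4 and (4) give
$$\operatorname{kt}(\pi)(-1)^{d(\pi)}[\mathbf I\sigma:\pi]=\kappa\operatorname{kt}(\sigma)(-1)^{d(\sigma)+c}\,m(\sigma,\pi).$$
Thus $m(\sigma,\pi)=n(\sigma,\pi)$, which proves assertion 1. Since $c\equiv d(\psi)-d(\psi_M)\pmod2$, the same equation proves assertion 2.

Taking dimensions in assertion 1 gives the description of $\Pi_\psi$. Taking the trace of $s$, multiplying by $\varepsilon_\psi(\pi)$, and using assertion 2 gives the character identity. ∎

*Proof of Corollary B.* Since $\psi_2$ is unipotent, the central part of $\lambda$ for $M_2$ is $\nu+\zeta/2$. Since $\psi$ is bounded, $\operatorname{ad}\nu$ has imaginary eigenvalues. So the weakly fair condition is exactly the condition on $\zeta$ in Theorem A, and that theorem applies to both steps.

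Members of $\Pi_{\psi_2}$ are unitary and weakly unipotent [AIMV, §§1, 3.7]. Their weakly fair cohomological induction vanishes outside the middle degree and is unitary there [KV, Ch. XII]. Thus, in each step, $n(\cdot,\cdot)$ is the multiplicity in an actual unitary representation.

By assertion 3, all constituents produced in the cohomological step belong to the packet of $M_1$. Applying assertion 1 twice gives
$$\iota^*\chi_\psi(\pi)\cong\bigoplus_{\sigma\in\Pi_{\psi_2}}\chi_{\psi_2}(\sigma)^{\oplus[\mathcal R(\sigma):\pi]}.$$
Each $\mathcal R(\sigma)$ is unitary of finite length, hence semisimple. This gives the asserted isomorphism. Identity (2) follows by applying assertion 3 twice. ∎

## 6. Wavefront sets

Let $\varphi$ now be any Langlands parameter, with the notation of §2.1. Let $W$ be the Weyl group of $G$. The Weyl group $W_R$ of $R$ is the integral Weyl group of $\lambda$. Let $\mathcal B$ be the full flag variety of $R$, and let $\rho:\mathcal B\to X$ be the projection. Grothendieck groups and homology in this section have complex coefficients.

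### 6.1. Standard facts

Write $\preceq$ for the two-sided Kazhdan–Lusztig preorder on irreducible representations of $W_R$, with the trivial representation minimal. Its equivalence classes are the families. Each family contains exactly one special representation.

For nilpotent $e\in\mathfrak r$, let $\mathcal B_e$ be its Springer fibre. Let $A_R(e)$ and $A_K(e)$ be the component groups of its centralizers. Put
$$E_e=H_{\rm top}(\mathcal B_e)^{A_R(e)},$$
with the Springer action normalized so that $E_0$ is trivial. The representation $E_e$ is irreducible, and this subspace is the whole $E_e$-isotypic component. Let $D_R(e)$ be the special representation in its family.

For a special representation $E$ of $W_R$, let $\mathbb O[E]$ be the nilpotent orbit of $\mathfrak g$ corresponding to the truncated induction $j_{W_R}^WE$. Here we use the usual Springer correspondence, in which the trivial representation corresponds to the regular orbit.

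We need the following four facts.

**(F1) Primitive ideals** ([V, §14], [BV, §3], [J]). An irreducible representation $\tilde\pi$ with regular infinitesimal character and integral Weyl group $W_R$ has a special Goldie rank representation $E(\tilde\pi)$. It occurs in the coherent continuation module $\mathbb C[W_R]\tilde\pi$. Every constituent $E$ of that module satisfies $E(\tilde\pi)\preceq E$. One has $\mathbb O(\tilde\pi)=\mathbb O[E(\tilde\pi)]$. If $E\preceq E'$ are special, then $\mathbb O[E']\subset\overline{\mathbb O[E]}$.

**(F2) Duality of orbits** ([BV, §3 and Appendix], [Ge]). The map $D_R$ is order preserving from nilpotent orbits to special representations, and is bijective on special orbits. If $e$ lies in a Levi subalgebra $\mathfrak l$, then $D_R(e)=j_{W_L}^{W_R}D_L(e)$. For $R={}^\vee G$, the orbit $\mathbb O[D_R(e)]$ is the Barbasch–Vogan dual of $e$.

**(F3) Cells** ([BV, §3], [BB]). Identify $\mathbb C[W_R]$ with the convolution Grothendieck algebra of $R$-equivariant sheaves on $\mathcal B\times\mathcal B$, sending $w$ to the constant sheaf on its orbit, extended by zero. Let $e'$ be special. Consider the simple perverse sheaves $IC_w$ whose singular supports have moment image, in either factor, contained in $\overline{R\cdot e'}$. They span a two-sided ideal containing the central idempotent of $D_R(e')$.

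**(F4) Characteristic cycles** ([T], [Ro]; see [CNT, §2]). Let $\mathcal L$ be the span of the closures of the conormal bundles of the $K$-orbits in $\mathcal B$. It is a $W_R$-module, and the characteristic cycle map $CC$ is equivariant for convolution. For nilpotent $e\in\mathfrak r^{-\theta}$, the cycles with moment image in $\overline{K\cdot e}$ form a submodule. Its quotient by the cycles lying over the boundary is $H_{\rm top}(\mathcal B_e)^{A_K(e)}$. Under this identification, the conormal closures correspond to the sums over the $A_K(e)$-orbits of components of $\mathcal B_e$.

There are finitely many nilpotent $K$-orbits in $\mathfrak r^{-\theta}$. So a generic $e\in T^*_{S,x}X$ has $K\cdot e$ dense in the moment image of $T_S^*X$. Fix such an $e$, and define
$$\mathbb O_\varphi=\mathbb O[D_R(e)].\tag{9}$$

### 6.2. Proof of Theorem C

Choose a regular translate of $\lambda$ whose Borel subgroup in $R$ is contained in $P$. For $\pi$ attached to $X$, the shifted pullback of $\mathcal P(\pi)$ is a simple perverse sheaf $\mathcal P(\tilde\pi)$ on $\mathcal B$. The representation $\pi$ is the translate of $\tilde\pi$ to $\lambda$ [ABV, Propositions 8.8 and 16.6]. In particular, they belong to the same strong real form and $\mathbb O(\pi)=\mathbb O(\tilde\pi)$.

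Let $\mathcal K$ be the equivariant Grothendieck group of $\mathcal B$. Under (4), convolution on $\mathcal K$ is dual to coherent continuation [ABV, Proposition 17.16]. Write $z_E\in\mathbb C[W_R]$ for the central idempotent of an irreducible representation $E$. It is self-adjoint for this pairing, since representations of Weyl groups are self-dual.

**The upper bound.** Let $\pi\in\Pi_\varphi^{mic}$, and put $E=E(\tilde\pi)$. Choose a special nilpotent $e'$ with $D_R(e')=E$.

By (F1), $z_E\tilde\pi\ne0$. Hence $\langle\tilde\pi,z_E\mathcal P'\rangle\ne0$ for some simple perverse sheaf $\mathcal P'$ on $\mathcal B$. By (F3), $\mathcal P(\tilde\pi)$ is then a composition factor of a perverse cohomology sheaf of some $IC_w*\mathcal P'$, where the moment image of $SS(IC_w)$ lies in $\overline{R\cdot e'}$.

The two components of a covector in $SS(IC_w)$ have opposite moment images. So the tensor product defining the convolution is noncharacteristic. The estimates for tensor products and proper direct images [KS, §5.4] show that $SS(IC_w*\mathcal P')$ also has moment image in $\overline{R\cdot e'}$.

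Since $\pi\in\Pi_\varphi^{mic}$, the moment image of $SS(\mathcal P(\tilde\pi))$ contains $e$. Therefore $e\in\overline{R\cdot e'}$, and (F2) gives
$$D_R(e)\preceq E(\tilde\pi).\tag{10}$$
Assertion 1 follows from (F1).

**Attainment on the quasi-split form.** Let $\mathcal K_0\subset\mathcal K$ be the annihilator of the representations of all strong real forms inequivalent to $\delta_0$. It is spanned by the simple perverse sheaves belonging to $\delta_0$. It is $W_R$-stable, because coherent continuation preserves each strong real form.

Trivial local systems parametrize representations of $\delta_0$ [ABV, Ch. 13]. Hence $\mathcal K_0$ contains the constant sheaf of every orbit, extended by zero.

The characteristic cycles of constant sheaves on orbits are triangular for the closure order, with diagonal entries $\pm1$. So some linear combination $\mathcal F_0$ of these sheaves on $X$ has $CC(\mathcal F_0)=[\overline{T_S^*X}]$. Let $\tilde S$ be the dense $K$-orbit in $\rho^{-1}(S)$, and put $\gamma=[\overline{T_{\tilde S}^*\mathcal B}]$. Then
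$$\rho^*\mathcal F_0\in\mathcal K_0,\qquad CC(\rho^*\mathcal F_0)=\pm\gamma.$$

Put $\mathcal F=z_{E_e}\rho^*\mathcal F_0\in\mathcal K_0$. Let $W_P$ be the Weyl group of a Levi factor of $P$. The Bruhat decomposition of the fibres of $\rho$ gives $\rho^*\rho_!=\sum_{w\in W_P}w$ and $\rho_!\rho^*=|W_P|$. So the image of $\rho^*$ is $\mathcal K^{W_P}$, which is stable under the central element $z_{E_e}$. Therefore
$$\mathcal F=\sum_\pi a_\pi\mathcal P(\tilde\pi),$$
where $\pi$ runs over the representations of $\delta_0$ attached to $X$.

The cycle $\gamma$ has moment image $\overline{K\cdot e}$. In the quotient described in (F4), it is the sum of one $A_K(e)$-orbit of components of $\mathcal B_e$. On $H_{\rm top}(\mathcal B_e)$, the idempotent $z_{E_e}$ is averaging over $A_R(e)$, a group that permutes the components. Hence the coefficient of $\gamma$ in $z_{E_e}\gamma$ is strictly positive.

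It follows that $\gamma$ occurs in $CC(\mathcal F)$. So there is a representation $\pi$ of $\delta_0$ such that $a_\pi\ne0$ and $\gamma$ occurs in $CC(\mathcal P(\tilde\pi))$. The second condition says that $\pi\in\Pi_\varphi^{mic}$. The first says that $\langle\tilde\pi,\mathcal F\rangle\ne0$, and so $z_{E_e}\tilde\pi\ne0$.

By (F1), $E(\tilde\pi)\preceq E_e$. With (10), this shows that the special representations $E(\tilde\pi)$ and $D_R(e)$ lie in the same family. They are therefore equal, and $\mathbb O(\pi)=\mathbb O_\varphi$. This proves assertion 2.

**Arthur parameters.** Let $\varphi=\varphi_\psi$ with $\psi$ nondegenerate. Then the nilpotent element of $\psi$ may be used as $e$ in (9).

Choose a maximal torus $T$ of the centralizer of $\psi(SL_2)$ containing $\psi(\mathbb C^\times)$, and put $L=Z_{{}^\vee G}(T)$. The element $e$ is distinguished in $\mathfrak l$, hence even in $\mathfrak l$. The elements $\nu$ and $\zeta$ are central in $\mathfrak l$. Thus $\operatorname{ad}\lambda$ has integer eigenvalues on $\mathfrak l$.

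Consequently $L$ is a Levi subgroup of both $R$ and ${}^\vee G$. By (F2) and transitivity of truncated induction,
$$j_{W_R}^WD_R(e)=j_{W_L}^WD_L(e)=D_{{}^\vee G}(e).$$
Hence $\mathbb O_\varphi=d_{BV}(\psi)$, which proves assertion 3. ∎

## References

- **[A]** J. Arthur, *The Endoscopic Classification of Representations*, AMS Colloq. Publ. 61, 2013.
- **[AAM]** J. Adams, N. Arancibia Robert, P. Mezo, *Equivalent definitions of Arthur packets for real classical groups*, arXiv:2108.05788.
- **[ABV]** J. Adams, D. Barbasch, D. Vogan, *The Langlands Classification and Irreducible Characters for Real Reductive Groups*, Birkhäuser, 1992.
- **[AIMV]** J. Adams, A. Ionov, L. Mason-Brown, D. Vogan, *The unitarity of Arthur packets for real reductive groups*, arXiv:2606.01609. Section numbers refer to the version treating general decompositions.
- **[AM]** N. Arancibia Robert, P. Mezo, *Equivalent definitions of Arthur packets for real unitary groups*, arXiv:2204.10715.
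- **[Ar]** N. Arancibia, *Characteristic cycles, micro local packets and packets with cohomology*, arXiv:1906.09214.
- **[BB]** W. Borho, J.-L. Brylinski, *Differential operators on homogeneous spaces III*, Invent. Math. 80 (1985).
- **[Br]** T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).
- **[BV]** D. Barbasch, D. Vogan, *Unipotent representations of complex semisimple groups*, Ann. of Math. 121 (1985).
- **[CNT]** D. Ciubotaru, K. Nishiyama, P. Trapa, *Regular orbits of symmetric subgroups on partial flag varieties*, in *Representation Theory, Complex Analysis, and Integral Geometry*, Birkhäuser, 2012.
- **[Ge]** M. Geck, *On the Kazhdan–Lusztig order on cells and families*, Comment. Math. Helv. 87 (2012).
- **[GM]** M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer, 1988.
- **[J]** A. Joseph, *On the associated variety of a primitive ideal*, J. Algebra 93 (1985).
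- **[KS]** M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- **[KV]** A. Knapp, D. Vogan, *Cohomological Induction and Unitary Representations*, Princeton, 1995.
- **[LS]** B. Liu, F. Shahidi, *On Jiang's wavefront sets conjecture for representations in local Arthur packets*, arXiv:2603.13465.
- **[MR]** C. Mœglin, D. Renard, *Sur les paquets d'Arthur des groupes unitaires et quelques conséquences pour les groupes classiques*, arXiv:1804.06121.
- **[Ri]** T. Richarz, *Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles*, J. Algebraic Geom. 28 (2019).
- **[Ro]** W. Rossmann, *Nilpotent orbital integrals in a real semisimple Lie algebra and representations of Weyl groups*, Progr. Math. 92, Birkhäuser, 1990.
- **[T]** T. Tanisaki, *Holonomic systems on a flag variety associated to Harish-Chandra modules and representations of a Weyl group*, Adv. Stud. Pure Math. 6 (1985).
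- **[V]** D. Vogan, *Irreducible characters of semisimple Lie groups IV*, Duke Math. J. 49 (1982).
- **[Y]** J. Yang, *The Arthur-packet support equality for real reductive groups*, arXiv:2609.19197.
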